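\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hd}{\hat d}

\begin{document}
\title{The linearized Calder\'on problem for harmonic differential forms and elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a smooth compact Riemannian manifold of dimension at least three, we find all the perturbations of a Laplace type system which have no first order effect on the Dirichlet to Neumann map over a given open piece of the boundary. Whatever their order, they are those produced by a differential change of the unknown. It follows that products of harmonic functions, or of harmonic forms, are complete in $L^2$, and that the linearized Dirichlet to Neumann map on $k$-forms determines a variation of the metric up to an infinitesimal diffeomorphism. No analyticity, symmetry or convexity is assumed. The same proof shows that, on a given manifold, local data determine any system reducible to Laplace type up to differential equivalence. The main step is to continue a kernel with a pole of arbitrary order along the diagonal, using the convexity of distance in a conformal metric of negative curvature.
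\end{abstract}

\section{Introduction}

Joshi and Lionheart \cite{jl}, extending a theorem of Lee and Uhlmann \cite{lu}, showed that the symbol of the Dirichlet to Neumann map on $k$-forms determines the Taylor series of the metric at the boundary. They were looking for a method that would serve for elliptic systems in general. Their argument computes the leading effect of a perturbation on the boundary data and checks that it is not zero. The global form of this question is the linearized Calder\'on problem: which perturbations, situated anywhere in the manifold, are invisible to first order? We answer it for every smooth metric in dimension at least three, for systems, for perturbations of any order, and with measurements on any open piece of the boundary. The method also gives a nonlinear statement for a wide class of systems.

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n\ge3$, and let $\Gamma\subset\p M$ be open and non-empty. An operator $P$ on a complex vector bundle $E$ is of \emph{Laplace type} if its principal symbol is $|\xi|^2I$. It is then the sum of $-\tr\nabla^2$ and an endomorphism, for a unique connection $\nabla$, which need not be unitary. The main example is the Hodge Laplacian $\Delta=d\delta+\delta d$. We write $P^t$ for the transpose, acting on $E^*$, and $\cS_\Gamma(P)$ for the space of smooth solutions of $Pu=0$ whose boundary values have compact support in $\Gamma$. By Green's formula, the first order effect of a perturbation $B$ on the data over $\Gamma$ is the bilinear form in (\ref{eq:hyp}) below. Our main result is

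\begin{thm}\label{thm:main}
Let $P_1,P_2$ be operators of Laplace type on bundles $E_1,E_2$ over $M$, with uniquely solvable Dirichlet problems. Let $B$ be a differential operator from $E_1$ to $E_2$, of order $m\ge0$, with coefficients in $L^2(M)$. Suppose that
\begin{equation}\label{eq:hyp}
\int_M\langle Bu,v\rangle\,dV=0\quad\text{for all }u\in\cS_\Gamma(P_1),\ v\in\cS_\Gamma(P_2^t).
\end{equation}

\noindent(i) In the interior of $M$ we have
\[B=P_2T+T'P_1,\]
where $T$ and $T'$ are differential operators of order at most $m-1$, with coefficients in $H^2_\loc$ and $L^2_\loc$ respectively. In particular $B=0$ if $m=0$.

\noindent(ii) If $B$ is smooth on $M$, then $T$ and $T'$ can be taken smooth on $M$, with the coefficients of $T$ and their first derivatives vanishing on $\Gamma$, and with $Tu=0$ on $\p M$ for all $u\in\cS_\Gamma(P_1)$. Conversely, every $B$ of this form satisfies (\ref{eq:hyp}).
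\end{thm}

The case $m=0$ says that the products $u\otimes v$ span a dense subspace of $L^2(M;E_1\otimes E_2^*)$. For harmonic functions on a Euclidean domain this is Calder\'on's theorem \cite{cal}, and with data on an arbitrary $\Gamma$ it is due to Dos Santos Ferreira, Kenig, Sj\"ostrand and Uhlmann \cite{dksj}. On manifolds it has been proved for certain conformal products \cite{dksa,kls} and K\"ahler manifolds \cite{gst}, and recently for analytic backgrounds by Busch, Liimatainen and Uhlmann \cite{blu}. As far as we know it was open for a general smooth metric, even for functions and with $\Gamma=\p M$. The case $m=2$ contains the linearization in the metric. This was studied by Sharafutdinov \cite{sh}, for a different Dirichlet to Neumann map on forms, and is treated in Section 2. Perturbations of higher order were considered in Euclidean space by Sahoo and Salo \cite{ss}.

Many systems in applications are not of Laplace type but become so when unknowns are added. We say that a differential operator $Q$ is of \emph{Laplace class} if
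\[PJ=RQ,\qquad Ju=(u,J'u),\]
for some differential operators $J'$, $R$ and some $P$ of Laplace type. Dirac type operators and the Stokes system with variable viscosity are of Laplace class with $J=I$. So is the system of isotropic elasticity, with $Ju=(u,\delta u)$. So is $\Delta^l$ plus any operator of order at most $l$, with $Ju=(\nabla^i\Delta^ju)_{i+j<l}$. For all these we have the following nonlinear result.

\begin{thm}\label{thm:systems}
Let $X$ be a connected Riemannian manifold without boundary, not necessarily complete, of dimension at least three. Let $Q_1,Q_2$ act between the same bundles, and suppose that they and their transposes are of Laplace class. Let $G_j$ be a pseudo-differential operator with $Q_jG_j=I$ and $G_jQ_j=I$ on compactly supported sections. Suppose that $Q_1=Q_2$ on a non-empty open set $\Omega$ and that the kernels of $G_1$ and $G_2$ agree on $\Omega\times\Omega$.

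Then there are differential operators $T,T',S$, of locally finite order and equal to the identity on a ball in $\Omega$, such that $Q_2T=T'Q_1$. On every open set, $T$ maps the solutions of $Q_1$ bijectively to those of $Q_2$, with inverse $S$.
\end{thm}

For instance, $X$ may be the interior of a body and $G_j$ the Green operator of a well-posed boundary problem, which need not be known. What remains for a particular system is the local problem of listing the possible operators $T$. The metric is given in Theorem \ref{thm:systems}, and we do not treat systems, such as fully anisotropic elasticity, whose characteristics are not those of a metric.

The nonlinear problem for the metric was solved in the analytic case in \cite{lau} for functions and in \cite{klu} for forms. For smooth metrics, a solution for functions has been announced by OpenAI \cite{oa1}, with an extension to unitary connections of rank two \cite{oa2}. Uniqueness for a nonlinear map does not imply injectivity of its derivative, and we use no result from these preprints. However, the outline of our proof is that of \cite{oa1}: a kernel which solves one equation in each variable is continued towards the diagonal, its flux through small spheres is identified, and the region where this succeeds is shown to have no frontier. Our kernel has a source term and a matrix valued pole of arbitrary order. In place of the analysis of spherical harmonics in \cite{oa1} we use a multiplier identity for the ultrahyperbolic operator $\Delta_x-\Delta_y$. The multiplier is the gradient of a convex function, as in the control theory of the wave equation \cite{yao}. The last step is a recursion on principal symbols, in the spirit of \cite{jl}.

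\section{Boundary conditions}

Let $M$ be oriented and let $i:\p M\to M$ be the inclusion. The natural Dirichlet to Neumann map on $k$-forms \cite{jl} is
\[\Pi_g:(i^*u,\,i^*{*u})\longmapsto(i^*{*du},\,i^*\delta u),\qquad\Delta u=0.\]
The first pair is equivalent to $u|_{\p M}$, and the two pairs together are equivalent to $u$ and its normal derivative on $\p M$. The Dirichlet problem is uniquely solvable, because a closed and co-closed form vanishing on $\p M$ is zero. The data on $\Gamma$ are unchanged by diffeomorphisms which fix $\Gamma$ pointwise, and to first order there is no other invariance.

\begin{cor}\label{cor:forms}
Let $0\le k\le n$, and let $g_\epsilon$ be a smooth family of metrics with $g_0=g$ and derivative $h$ at $\epsilon=0$. The derivative of $\Pi_{g_\epsilon}f$ at $\epsilon=0$ vanishes on $\Gamma$, for all smooth $f$ compactly supported in $\Gamma$, if and only if $h=\mathcal L_Vg$ for a smooth vector field $V$ which is tangent to $\p M$ and zero on $\Gamma$.
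\end{cor}

The freedom in the order of $B$ also lets us identify the differential symmetries of the boundary data. For $P$ of Laplace type with uniquely solvable Dirichlet problem, let $\Lambda$ be the map $u|_{\p M}\mapsto\nabla_\nu u|_{\p M}$ on solutions, where $\nu$ is the unit normal.

\begin{cor}\label{cor:sym}
Let $S$ be a differential operator of order $l$ on $E|_{\p M}$, and suppose that $\Lambda Sf=S\Lambda f$ on $\Gamma$ for all $f\in C_c^\infty(\Gamma;E)$. Then there are differential operators $T,T'$ on $M$, with $T$ of order at most $l$, such that $PT=T'P$ and $(Tu)|_{\p M}=S(u|_{\p M})$ for all $u\in\cS_\Gamma(P)$. The trace-free part of the symbol of order $l$ of $S$ extends from $\Gamma$ to a conformal Killing tensor on $M$, with values in $\operatorname{End}E$.
\end{cor}

In particular, if the scalar Dirichlet to Neumann map commutes with the boundary Laplacian, a situation studied in \cite{gklp,spe}, then $M$ carries a second order symmetry operator in the sense of \cite{east} and a non-zero trace-free conformal Killing tensor of rank two. Both corollaries are proved at the end of Section 4.

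\section{Continuation of kernels}

In this section $U\subset\mathbb R^n$ is a neighbourhood of $0$ with a metric $g$. Let $A$ and $A'$ be operators of Laplace type on trivial bundles over $U$. They act, in $x$ and in $y$ respectively, on functions $K(x,y)$ with values in the tensor product of the fibres, and so they commute. We call $K$ \emph{tame} over an open set $W$ if for each compact $W'\subset W$ some $|x-y|^LK$ belongs to $L^2(W'\times W')$.

Fix $F$, tame over $U$, with $A'F=0$ off the diagonal. By a \emph{solution} we mean a locally square integrable function, on an open set disjoint from the diagonal, such that
\[AK=F,\qquad A'K=0.\]
Since $A+A'$ is of Laplace type on the product, solutions are locally in $H^2$, are smooth if $F$ is, and have the unique continuation property. On a product $X\times Y$ away from the diagonal, with $X$ a small ball, a right inverse of $A$ applied to $F$ gives a particular solution. On such a product we may therefore assume that $F=0$.

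\begin{prop}\label{prop:core}
Let $\Omega\subset U$ be an open ball with $0\in\p\Omega$. Let $K$ be a solution on $(\Omega\times U)\cup(U\times\Omega)$ minus the diagonal, tame over $\Omega$. Then for some neighbourhood $U'$ of $0$ it extends to a solution on $U'\times U'$ minus the diagonal, tame over $U'$.
\end{prop}

We use the classical Carleman estimate \cite[Chapter VIII]{hor}. Suppose that on the closure of a bounded domain $X$ we have $d\phi\ne0$, and that $\Hess\phi$, for $g$ or a metric conformal to it, has positive trace on every $2$-plane containing $\nabla\phi$. Then for large $\tau$
\begin{equation}\label{eq:carl}
\tau^{3/2}\|e^{\tau\phi}w\|+\tau^{1/2}\|e^{\tau\phi}\nabla w\|\le C\|e^{\tau\phi}Aw\|,\qquad w\in H^2_0(X).
\end{equation}
Matrix valued lower order terms are absorbed by the left side. Taking for $\phi$ a large negative power of $|x-z|$ gives the three ball inequality
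\[\|u\|_{L^2(B(z,r_2))}\le C\|u\|^\theta_{L^2(B(z,r_1))}\|u\|^{1-\theta}_{L^2(B(z,r_3))},\qquad Au=0.\]
The exponent is uniform over bounded, uniformly elliptic families of operators, and it can be taken close to $1$ when $r_2$ is close to $r_1$.

Let $\rho(x)$ be the distance from $x$ to $\Omega$. The first lemma uses doubly orthogonal bases, as in \cite{zer,oa1}.

\begin{lemma}\label{lem:cross}
There is $c>0$ such that, near $(0,0)$, $K$ extends to the set
\[\min(\rho(x),\rho(y))<c|x-y|.\]
\end{lemma}

\begin{proof}
Let $x_0\in\p\Omega$ be near $0$ and let $\varrho$ be small. Move $x_0$ to the origin and dilate by $1/\varrho$; the operators stay in a bounded family. Put
\[X=\{|x|<\tfrac14\},\quad Y=\{\tfrac12<|y|<2\},\quad Y'=\{\tfrac23<|y|<\tfrac32\},\]
and let $Y_0$ be the ball of radius $1/8$ centred at distance $1$ along the inner normal of $\Omega$. We may assume $F=0$ on $X\times Y$.

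Restriction to $Y_0$ is injective and smoothing on the $L^2$ solutions of $A'$ in $Y$. That space therefore has an orthonormal basis $e_j$ which is orthogonal in $L^2(Y_0)$, with norms $s_j$ there decreasing faster than any power of $j$. A chain of three ball inequalities gives $\|e_j\|_{L^2(Y')}\le Cs_j^{\theta_0}$, with $\theta_0>0$ independent of $x_0$ and $\varrho$.

Let $z$ be the point at distance $1/16$ along the inner normal, and put $X_\pm=B(z,\frac1{16}\pm\eta)$. The functions
\[k_j(x)=s_j^{-2}\int_{Y_0}K(x,y)\overline{e_j(y)}\,dy\]
satisfy $Ak_j=0$ in $X$ and $\|k_j\|_{L^2(X)}\le C/s_j$. On $X_-\Subset\Omega$ they are the coefficients of $K(x,\cdot)$ in the basis $e_j$, so their norms there are bounded. Fix $\eta$, independently of $x_0$ and $\varrho$, so small that the three ball inequality gives $\|k_j\|_{L^2(X_+)}\le Cs_j^{-\theta_0/2}$. Then $\sum k_j(x)e_j(y)$ converges on $X_+\times Y'$ to a solution. By unique continuation in $x$, it equals $K$ wherever $x\in\Omega$ or $y\in\Omega$.

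These extensions cover $\rho(x)<c|x-y|$. They agree with each other, since each is the continuation of $K(\cdot,y)$ along the normal segment from $\Omega$ to $x$. The same construction with the variables exchanged covers $\rho(y)<c|x-y|$. If both inequalities hold and $c$ is small, the normal segment from $\Omega$ to $y$ lies in $Y'$. The first extension is then also the continuation of $K(x,\cdot)$ along this segment, so the two agree.
\end{proof}

The next lemma is an analogue of the Hartogs--Levi extension theorem. Given a function $\Theta(x,y)$ and a vector $V=(V_1,V_2)$ on the product, we write $V^\perp$ for the pair of components of $V_1$ and $V_2$ orthogonal to $\nabla_x\Theta$ and $\nabla_y\Theta$.

\begin{lemma}\label{lem:levi}
Let $\Theta$ be smooth and vanish at a point off the diagonal, with $\nabla_x\Theta\ne0$ and $\nabla_y\Theta\ne0$ there. Suppose that at this point, for the product of a metric conformal to $g$ with itself and for some $\kappa>0$,
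\[\Hess\Theta(V,V)\ge\kappa|V^\perp|^2-\tfrac\kappa{10}|V|^2.\]
Then any solution on $\{\Theta>0\}$ near the point extends to a neighbourhood of it.
\end{lemma}

\begin{proof}
Assume $F=0$, and take normal coordinates $z=(x,y)$ about the point. The function
\[\phi(z)=d\Theta(0)z+\tfrac\kappa2|z^\perp|^2-\tfrac\kappa{10}|z|^2\]
is a sum $\phi_1(x)+\phi_2(y)$. On a small product of balls $X\times Y$, both summands satisfy the hypothesis of (\ref{eq:carl}), and $\Theta\ge\phi+\kappa'|z|^2$ with $\kappa'>0$. Let $\eta\in C_c^\infty(X\times Y)$ equal $1$ for $|z|\le r_1$, and put $\delta_0=\kappa'r_1^2/2$. Choose a ball $Z\subset\{|z|<r_1\}$ about $0$ on which $\phi>-\delta_0/2$, with $Z\cap\{\Theta>0\}$ connected. Then choose $0<\delta<\delta_0/2$ such that $\phi>2\delta$ somewhere in $Z$.

Let $w=\chi(\Theta)K$, where $\chi=0$ below $\delta$ and $\chi=1$ above $2\delta$. Put
\[f_1=\eta Aw,\qquad f_2=\eta A'w,\qquad e=A'f_1-Af_2.\]
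Then $f_1$ and $f_2$ are supported in $\{\phi\le2\delta\}$. The error $e$ is supported where $\Theta\le2\delta$ and $|z|\ge r_1$, hence in $\{\phi\le-\delta_0\}$. Writing $\|u\|_\tau=\|e^{\tau\phi}u\|_{L^2}$, we have $\|e\|_\tau\le Ce^{-\tau\delta_0}$.

By (\ref{eq:carl}), $AH_0^2(X)$ is closed in $L^2(X,e^{2\tau\phi_1}dx)$. Let $\pi_\tau$ be the orthogonal projection onto it and let $L_\tau=A^{-1}\pi_\tau$. These operators are bounded uniformly in $\tau$ and commute with $A'$. Since $\pi_\tau Af_2=Af_2$, we have $A'(1-\pi_\tau)f_1=(1-\pi_\tau)e$. The estimate (\ref{eq:carl}) in $y$ then gives $\|(1-\pi_\tau)f_1\|_\tau\le Ce^{-\tau\delta_0}$. Hence $u_\tau=L_\tau f_1$ satisfies
\[\|Au_\tau-f_1\|_\tau+\|A'u_\tau-f_2\|_\tau\le Ce^{-\tau\delta_0},\qquad\|u_\tau\|_\tau\le Ce^{2\tau\delta}.\]
Applying (\ref{eq:carl}) in $x$ to $u_{\tau+1}-u_\tau$ gives $\|u_{\tau+1}-u_\tau\|_\tau\le Ce^{-\tau\delta_0}$. So $u_\tau$ converges in $L^2(Z)$ along the integers. The limit $u$ satisfies $Au=f_1$ and $A'u=f_2$, and it vanishes where $\phi>2\delta$. Thus $w-u$ is a solution in $Z$. It equals $K$ on an open set, and therefore on $Z\cap\{\Theta>0\}$.
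\end{proof}

We apply this by \emph{sweeping}. Let $\{\Theta_a>0\}$ be an increasing family of domains, depending smoothly on a parameter $a$ in a compact interval, with $K$ defined on the first. Suppose that the parts of their boundaries on which $K$ is not yet defined stay in a compact set and satisfy Lemma \ref{lem:levi}. Then $K$ extends to the last domain. Indeed, the set of attainable parameters is closed, by taking unions. It is open by compactness, the local extensions being compatible in a thin neighbourhood of the boundary by unique continuation. In both our applications the section of the domain at fixed $x$ is the exterior of a nearly round ball containing $x$. Different extensions therefore agree, by unique continuation in $y$.

\begin{lemma}\label{lem:hyp}
For each $\delta>0$ there is a neighbourhood of $(0,0)$ in which $K$ extends to the set $|x-y|>\delta\rho(x)$.
\end{lemma}

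\begin{proof}
Outside $\overline\Omega$ consider the metric $g/\rho_g^2$, where $\rho_g$ is the $g$-distance to $\Omega$, and let $d$ be its distance function. As their centres tend to $0$, its balls of any fixed radius converge smoothly to hyperbolic balls. By Lemma \ref{lem:cross}, $K$ is defined near $(0,0)$ where $d>R_0$, for some $R_0$. In hyperbolic space $\Hess d(V,V)\ge\tanh(d/2)|V^\perp|^2$. Fix a small $\delta_1>0$. It follows that $d(x,y)-\beta(x)-a$ satisfies the hypothesis of Lemma \ref{lem:levi} on its zero set, for $\delta_1\le d\le2R_0+2$ and $x$ near $0$, provided that the first two derivatives of $\beta$ in this metric are small enough.

Let $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$, with $0\le\chi\le1$, and take
\[\beta=(R_0+1)\Big(1-\chi\big(\epsilon\log(|x|/s_1)\big)\,\chi\big(\epsilon\log(s_2/\rho)\big)\Big).\]
Its derivatives are $O(\epsilon)$, uniformly for small $s_1$ and $s_2$, and it equals $R_0+1$ outside a compact set. Fix $\epsilon$ and $s_1$, and sweep from $a=R_0+1$ down to $a=\delta_1$. Letting $s_2\to0$, we obtain $K$ wherever $d>\delta_1$ and $|x|<s_1e^{-1/\epsilon}$. As $\delta_1$ was arbitrary, this proves the lemma.
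\end{proof}

The neighbourhood in this lemma shrinks with $\delta$. To reach the diagonal over a fixed neighbourhood we use thinner tubes. Take coordinates in which $g(0)=I$ and the inner normal of $\Omega$ at $0$ is $-e_n$, and dilate by a large factor. Given $\alpha,\delta>0$, we may then assume the following on $\{|x|<5\}$:
\begin{itemize}
\item $\Omega$ contains the unit ball about $-e_n$;
\item $g$ is within $\alpha$ of the Euclidean metric in $C^4$, and the coefficients of $A-\Delta_g$ and $A'-\Delta_g$ are at most $\alpha$;
\item $K$ is defined wherever $|x-y|>\delta$.
\end{itemize}
Put $t=1-|x+e_n|^{-2}$, so that $t(0)=0$ and $\{t<0\}\subset\Omega$, and let $D$ be the shell $\{-3<t<3/4\}$. For $\sigma\ge1$ and $-4\le a\le1/4$ define on $D$
\[\omega=\sigma^{-1}\log\big(1+e^{\sigma(t-a)}\big),\qquad r=(\epsilon\omega)^N,\qquad\hat g=g/r^2.\]
We fix $N$ large, then $\epsilon$ small, then $\delta=(\epsilon/7)^N/10$, and finally $\alpha$ and the dilation. Note that $e^{-6\sigma}\le\omega\le6$.

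Let $\hd(x,y)$ be the distance in $\hat g$, and write $r=r(x)$, $r_+=r^{1-1/N}$ and $R=r^{-1/2}$. Conformal covariance gives
\[r^{(n+2)/2}\,\Delta_g\,r^{-(n-2)/2}=\Delta_{\hat g}+\hat q\]
for a scalar function $\hat q$. Gradients, norms and volumes in the next two lemmas refer to $\hat g$.

\begin{lemma}\label{lem:geom}
Let $-2\le t(x)\le2/3$ and $0<\hd\le3R$. Then $\hd$ is smooth, the ratios $r(y)/r(x)$ and $r\hd/|x-y|$ are close to $1$, and
\begin{gather}
\Hess\hd(V,V)\ge cr^2\hd\,|V^\perp|^2,\label{eq:hess}\\
|\Delta_{\hat g,x}\hd-\Delta_{\hat g,y}\hd|\le Cr_+^3\hd^{\,2},\qquad|\hat q|\le Cr_+^2,\qquad|\hat q(x)-\hat q(y)|\le Cr_+^3\hd.\label{eq:small}
\end{gather}
The constants do not depend on $\sigma$, $a$, $\epsilon$ or the dilation.
\end{lemma}

\begin{proof}
The $j$th derivative of $\log\omega$ in $t$ is $O(\omega^{-j})$, so the $j$th derivatives of $\log r$ in $x$ are $O(r^{-j/N})$. On a Euclidean ball of radius $10r^{1/2}$ the metric $\hat g$ is therefore nearly a constant multiple of the Euclidean one, which gives the first assertions. Moreover $\hat q$ and the curvature of $\hat g$ are $O(r_+^2)$, and their covariant derivatives are $O(r_+^3)$. Along the geodesic $\gamma$ from $x$ to $y$, the Riccati equation gives
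\[-\Delta_{\hat g,y}\hd=\frac{n-1}{\hd}-\int_0^{\hd}(s/\hd)^2\operatorname{Ric}(\dot\gamma,\dot\gamma)\,ds+O(r_+^4\hd^{\,3}).\]
The formula in $x$ is the same with $s$ replaced by $\hd-s$ in the weight. This proves (\ref{eq:small}).

The function $\log\omega$ is increasing and concave in $t$, because $\log(1+e^u)\le e^u$. Also $\lambda=N\,\p_t\log\omega\ge N/12$. By the formula for a conformal change, the curvature of $\hat g$ on a plane $\Sigma$ is at most
\[r^2\Big(K_g(\Sigma)+\lambda\tr_\Sigma\Hess_gt-\lambda^2|(\nabla^g t)^{\perp\Sigma}|_g^2\Big).\]
The Euclidean Hessian of $t$ has the eigenvalue $-6|x+e_n|^{-4}$ radially and $2|x+e_n|^{-4}$ tangentially. Hence $\tr_\Sigma\Hess_gt\le-c$ if $\Sigma$ nearly contains $\nabla^gt$, and otherwise $|(\nabla^gt)^{\perp\Sigma}|_g\ge c$. For $N$ large the curvature is therefore at most $-r^2$. The second variation formula now gives
\[\Hess\hd(V,V)\ge\int_0^{\hd}\big(|\dot J|^2+\tfrac12r^2|J|^2\big)\,ds,\]
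where $J$ is the normal Jacobi field with end values $V^\perp$. Since $r\hd\le1$, this implies (\ref{eq:hess}).
\end{proof}

For each $\sigma$ we now sweep with the domains $\{\hd>1/2\}$, letting $a$ increase from $-4$ to $1/4$. When $a=-4$, or when $t(x)\ge2/5$, we have $r\ge(\epsilon/7)^N$, so $K$ is already defined on the domain and its boundary. This is also true when $t(x)<0$. What has to be crossed lies over the compact set $0\le t\le2/5$, and (\ref{eq:hess}) allows us to cross it.

From now on $a=1/4$. Then $r\to0$ on $\{t<1/4\}$ as $\sigma\to\infty$, so $K$ is defined off the diagonal near $(0,0)$. It remains to bound it. Put
\[v=(r(x)r(y))^{(n-2)/2}K,\qquad\mu=(\hd-1)\hd^{\,n},\qquad\chi=\chi_1(\hd/R)\chi_2(x).\]
Here $\chi_1=1$ below $1$ and $\chi_1=0$ above $2$, while $\chi_2=1$ on $\{-1\le t\le1/2\}$ and is supported in $\{-2<t<2/3\}$. Both take values in $[0,1]$. All integrals in the next lemma are over $\{\hd\ge1\}$.

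\begin{lemma}\label{lem:energy}
Let $e=r^2\mu\hd\,(|\nabla v|^2+\hd^{-2}|v|^2)$. With $C$ independent of $\sigma$,
\[\int\chi e\le e^{C\sigma}\Big(\int_{\supp\chi}|F|^2+\int_{\supp d\chi}\big(|\nabla v|^2+|v|^2\big)\Big).\]
\end{lemma}

\begin{proof}
Write $\cE$ for any quantity bounded by the right side, and $o(1)$ for a constant which is small when $\epsilon$ and $\alpha$ are. Since $r\ge e^{-C\sigma}$, powers of $r$ and $\hd$ may be absorbed in $\cE$. In each variable $v$ satisfies
\begin{equation}\label{eq:v}
(\Delta_{\hat g}+\hat q)v=O(\alpha r)|\nabla v|+O(rr_+)|v|,
\end{equation}
with an additional multiple of $F$ in the variable $x$.

Let $\gamma=\hat g^{-1}\oplus(-\hat g^{-1})$, regarded as a map from covectors to vectors on the product. Put $\Box=\operatorname{div}\gamma\, d$ and
\[Y=\gamma\,d\hd=\nabla_x\hd-\nabla_y\hd.\]
The tensor $\gamma$ is parallel and $Y\hd=0$. Multiply $\Box v$ by $\chi\mu Y\bar v$ and integrate by parts. There is no boundary term, since $\mu=0$ where $\hd=1$, and we obtain
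\begin{multline}\label{eq:rellich}
\int\chi\Big(\mu'|Yv|^2+\mu\Hess\hd(\gamma\,dv,\gamma\,d\bar v)\Big)\\
=\int\chi\mu\Big(\tfrac12(\operatorname{div}Y)\,\gamma(dv,d\bar v)-\operatorname{Re}(\Box v\cdot Y\bar v)\Big)+\cE.
\end{multline}
Here $\mu'$ is the derivative in $\hd$.

By (\ref{eq:small}), the first term on the right is at most $C\int\chi\,r_+^3r^{-2}\hd\,e$. This is $o(1)\int\chi e$, as $\hd\le2r^{-1/2}$. For the second term we use $\mu^2\le\mu'\mu\hd$, so that
\[\mu|\Box v||Yv|\le\tfrac12\mu'|Yv|^2+\tfrac12\mu\hd\,|\Box v|^2.\]
Subtracting the two equations (\ref{eq:v}), and using (\ref{eq:small}) for the difference of the potentials, gives
\[|\Box v|\le C\alpha r|\nabla v|+C(r_+^3\hd+rr_+)|v|+e^{C\sigma}|F|.\]
Both $r_+^6r^{-2}\hd^{\,4}$ and $r_+^2\hd^{\,2}$ are $o(1)$, so $\int\chi\mu\hd\,|\Box v|^2\le o(1)\int\chi e+\cE$. On the left of (\ref{eq:rellich}) we use (\ref{eq:hess}) and $\mu'\ge r^2\mu\hd$. The result is
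\begin{equation}\label{eq:tang}
\int\chi r^2\mu\hd\,\Big(|Yv|^2+|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2\Big)\le o(1)\int\chi e+\cE.
\end{equation}

It remains to control $v$ and its radial derivative in $y$, since the radial derivative in $x$ differs from the latter by $Yv$. Fix $x$ and use polar coordinates in $y$, with radius $s=\hd$. On the support of $\chi$ we have $\Hess s=(1+o(1))s^{-1}(\hat g-ds^2)$. Let $b=(s-1)^2s^{n+1}$. Multiplying the equation in $y$ by $\chi b\,\p_s\bar v$ and integrating gives
\[\int\chi r^2\Big(b'-\frac{n-1}sb\Big)|\p_sv|^2\le C\int\chi r^2b'|\nabla_y^\perp v|^2+o(1)\int\chi e+\cE.\]
The lower order terms contribute $o(1)\int\chi e$ because $b\le\mu s^2$ and $r_+s=o(1)$. Now $b'-(n-1)b/s\ge2\mu s$ and $b'\le C\mu s$. So we may add $|\p_sv|^2$ to the bracket in (\ref{eq:tang}).

Finally, integrate the divergence in $y$ of $\chi(s-1)^2s^{n-1}|v|^2\p_s$ and apply the Cauchy--Schwarz inequality. This gives
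\[\int\chi r^2\mu s^{-1}|v|^2\le C\int\chi r^2\mu s\,|\p_sv|^2+\cE.\]
Altogether $\int\chi e\le o(1)\int\chi e+\cE$. The integrals are finite, because $K$ is defined on $\{\hd>1/2\}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Write $r_\sigma$ for $r$, and let $I(\sigma)$ be the Euclidean integral of $|K|^2$ over
\[-1\le t(x)\le\tfrac12,\qquad3r_\sigma(x)\le|x-y|\le1.\]
Directly from the definition, $\omega_{\sigma/2}\le C\omega_\sigma^{1/2}$. Hence $r_{\sigma/2}\le r_\sigma^{1/2}/100$ if $\epsilon$ is small.

Consider the right side in Lemma \ref{lem:energy}. Interior estimates on balls of radius $r/100$ bound $\nabla v$ in terms of $K$ and $F$ on a slightly larger set, with a loss $e^{C\sigma}$. The integrals of $|F|^2$ are at most $e^{C\sigma}$, since $F$ is tame. The set on which $K$ is needed has three parts.
\begin{itemize}
\item Where $t(x)\le-9/10$, the point $x$ lies in a compact subset of $\Omega$. Tameness over $\Omega$ gives the bound $e^{C\sigma}$.
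\item Where $t(x)\ge2/5$ we have $|x-y|\ge2\delta$, and there is a fixed bound.
\item Elsewhere $|x-y|\ge r_\sigma^{1/2}/2$, and the integral is at most $I(\sigma/2)$.
\end{itemize}
The left side in the lemma controls the part of $I(\sigma)$ with $\hd\le R$, and the rest is at most $I(\sigma/2)$. Therefore
\[I(\sigma)\le e^{C\sigma}\big(I(\sigma/2)+1\big),\qquad\sigma\ge2.\]
Iterating from $\sigma=1$ gives $I(\sigma)\le e^{C'\sigma}$ for $\sigma=2^j$. Where $t\le1/8$ we have $3r_\sigma\le e^{-\sigma}$. So, for $x$ near $0$, the integral of $|K|^2$ over $e^{-\sigma}\le|x-y|\le1$ is at most $e^{C'\sigma}$ for these $\sigma$. Hence $K$ is tame near $0$.
\end{proof}

\section{Factorization and symbol calculation}

Let $P$ be of Laplace type. By the decomposition of polynomials into harmonic ones, every differential operator on its bundle can be written uniquely as
\begin{equation}\label{eq:red}
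\sum_la_l\cdot\nabla^l+SP,
\end{equation}
where $a_l$ is a trace-free symmetric $l$-tensor with values in homomorphisms and $S$ is a differential operator. We call the first sum the \emph{reduced form}, and use $\equiv$ for equality modulo operators $SP$.

\begin{lemma}\label{lem:op}
A tame solution $K$ as in Proposition \ref{prop:core} is, near $(0,0)$ and off the diagonal, the kernel of a continuous operator $\tilde K:C_c^\infty\to H^2_\loc$. If $F$ is smooth off the diagonal, then $\tilde K$ maps into $C^\infty$.
\end{lemma}

\begin{proof}
Let $P=(A')^t$. For a solution $u$ of $Pu=0$ near $x$ put
\[\ell_x(u)=\int K(x,y)\,P(\chi u)(y)\,dV(y),\]
where $\chi$ is a cutoff equal to $1$ near $x$. This does not depend on $\chi$. Shrinking $\chi$ and using tameness, we find an $l$ such that, for almost every $x$, $\ell_x(u)=0$ whenever the $l$-jet of $u$ at $x$ is zero.

The $l$-jet of a solution is determined by the trace-free parts of its symmetrized derivatives. These can be prescribed freely, by perturbing harmonic polynomials on a small ball. Choose solutions $u_i$ whose $l$-jets form a basis for the jets of solutions at each point near $0$. Then $\ell_x(u)=T^\sharp u(x)$ for a reduced operator $T^\sharp$ whose coefficients are smooth combinations of the functions $\ell_x(u_i)$. These functions are in $H^2$, and are smooth if $F$ is.

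Let $G$ be the Dirichlet Green operator of $P$ on a small ball about $0$, and let $\zeta$ be a cutoff in that ball, equal to $1$ on a smaller ball $U''$. For $\varphi\in C_c^\infty(U'')$ and $x\in U''\setminus\supp\varphi$, pairing $K(x,\cdot)$ with $P((\zeta-\chi)G\varphi)$ gives zero. That is,
\[K\varphi=T^\sharp G\varphi-K[P,\zeta]G\varphi\quad\text{at }x.\]
The right side makes sense for all $x\in U''$, and we take it as $\tilde K\varphi$.
\end{proof}

Both theorems rest on the following factorization.

\begin{prop}\label{prop:global}
Let $X$ be a connected Riemannian manifold without boundary, of dimension at least three. Let $Q_2$ and $Q_1^t$ be of Laplace class, and let $G_j$ be an inverse of $Q_j$ as in Theorem \ref{thm:systems}. Let $B$ be a differential operator vanishing on an open set $\Omega$, and let $H$ be an operator such that
\[Q_2H=BG_1,\qquad HQ_1=G_2B\]
on compactly supported smooth sections. Suppose that the kernel of $H$ vanishes on $\Omega\times\Omega$. Assume either that $B$ has smooth coefficients, or that it has $L^2_\loc$ coefficients and both $Q_j$ are of Laplace type.

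Then for any ball $\Omega_0\Subset\Omega$ there are differential operators $T,T'$ of locally finite order, vanishing on $\Omega_0$, such that $B=Q_2T+T'Q_1$ and
\begin{equation}\label{eq:star}
Hf=TG_1f\quad\text{for all }f\in C_c^\infty(\Omega_0).
\end{equation}
Their coefficients are smooth in the first case, and in $H^2_\loc$ and $L^2_\loc$ respectively in the second.
\end{prop}

\begin{proof}
Solutions of $Q_2$ and of $Q_1^t$ have the unique continuation property, since these operators are of Laplace class. Consider the set of points near which (\ref{eq:star}) holds for some $T$ of the stated regularity. It is open, and it contains $\Omega$, where we may take $T=0$. Let $\cO$ be its component containing $\Omega_0$. A partition of unity gives a single $T$ on $\cO$ which satisfies (\ref{eq:star}) and vanishes on $\Omega_0$.

On $\cO$ put $T'=(B-Q_2T)G_1$. By (\ref{eq:star}) its kernel vanishes for $y\in\Omega_0$. The kernel solves $Q_1^t$ in $y$ on the connected set $X\setminus\{x\}$, so it is supported on the diagonal. Thus $T'$ is a differential operator, with the stated regularity, and $B=Q_2T+T'Q_1$ on $\cO$. We must show that $\cO=X$.

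On $\cO\times\cO$, the kernel of $W=H-G_2T'-TG_1$ satisfies $Q_2W=0$ and $WQ_1=0$. It vanishes on $\Omega_0\times\Omega_0$, and hence identically. So we can define a kernel off the diagonal by
\[K=TG_1\ \text{ on }\cO\times X,\qquad K=H-G_2T'\ \text{ on }X\times\cO.\]
It is tame over $\cO$, and off the diagonal it satisfies
\begin{equation}\label{eq:K}
Q_{2,x}K=B_xG_1,\qquad Q^t_{1,y}K=0.
\end{equation}

If $\cO\ne X$, there is a coordinate ball $\Omega_1\subset\cO$ with a point $p\in\p\cO$ on its boundary. Let $AJ_2=R_2Q_2$ and $A'J_1=R_1Q_1^t$ be reductions to Laplace type. In the second case of the proposition we take each $J_j$ and $R_j$ to be the identity. Then Proposition \ref{prop:core} applies at $p$ to
\[K^\sharp=J_{2,x}J_{1,y}K,\qquad F=R_{2,x}B_xJ_{1,y}G_1.\]
We define $K$ near $(p,p)$ as the first block of the extension of $K^\sharp$.

The equations (\ref{eq:K}) persist. Indeed, $Q^t_{1,y}$ applied to the first $y$-block of $K^\sharp$ gives a solution of $A$ in $x$ which vanishes for $x\in\Omega_1$, and so is zero. Likewise $Q_{2,x}$ applied to the first $x$-block, minus $B_xJ_{1,y}G_1$, is a solution of $A'$ in $y$ which vanishes for $y\in\Omega_1$.

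By Lemma \ref{lem:op}, $K$ is off the diagonal the kernel of an operator $\tilde K$. By (\ref{eq:K}), $\tilde T=\tilde KQ_1$ is local. It is therefore a differential operator near $p$, and it has the required regularity. Let $u=G_1f$ with $f\in C_c^\infty(\Omega_0)$, and let $\chi$ be a cutoff equal to $1$ near $p$. Near $p$ we have $\tilde Tu=KQ_1(\chi u)$, where $Q_1(\chi u)$ vanishes near $p$. Hence
\[Q_2\tilde Tu=BG_1Q_1(\chi u)=Bu=Q_2Hf\quad\text{near }p.\]
On $\Omega_1$ near $p$ we also have $\tilde Tu=TG_1Q_1(\chi u)=Tu=Hf$. By unique continuation, $\tilde Tu=Hf$ on a ball about $p$ which does not depend on $f$. So $p\in\cO$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:systems}]
Apply the proposition with $B=Q_2-Q_1$ and $H=G_1-G_2$, obtaining $T_1$ and $T_1'$. Then $T=I-T_1$ and $T'=I+T_1'$ satisfy $Q_2T=T'Q_1$, and $G_2f=TG_1f$ for $f\in C_c^\infty(\Omega_0)$. Exchanging the two systems gives $S$. The kernel of $(ST-I)G_1$ vanishes for $y\in\Omega_0$, so as before this is a differential operator $S'$, and $ST-I=S'Q_1$. The same applies to $TS$.
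\end{proof}

For operators of Laplace type we can control $T$ by a symbol calculation. Let $T=\sum_{l\le L}a_l\cdot\nabla^l$ be reduced with respect to $P_1$. Let $\cD$ be the trace-free part of the symmetrized covariant derivative, formed with the connections of $P_1$ and $P_2$. Expanding $P_2T$, and commuting $\tr\nabla^2$ past $\nabla^l$, we find that the coefficient of order $l+1$ in its reduced form is
\begin{equation}\label{eq:rec}
-2\cD a_l+(\text{terms in }a_{l+1},\dots,a_L\text{ and their derivatives}).
\end{equation}
We need the following known properties of the conformal Killing operator $\cD$; compare \cite{ds}.

\begin{lemma}\label{lem:kill}
If $\cD a=0$ on a connected open set, and $a$ vanishes on an open subset or on a piece of hypersurface, then $a=0$. If $\cD a$ is smooth up to $\p M$, then so is $a$.
\end{lemma}

\begin{proof}
Identify trace-free symmetric tensors with polynomials in $\xi$ modulo $|\xi|^2$. The symbol of $\cD$ at a complex covector $\eta\ne0$ is multiplication by $\eta\cdot\xi$. This is injective, because $|\xi|^2$ is irreducible for $n\ge3$. In particular $\cD$ is overdetermined elliptic, so $a$ is smooth wherever $\cD a$ is.

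By the Nullstellensatz there is $j$ such that $\nabla^ja$ is a linear combination of lower derivatives of $a$ and derivatives of $\cD a$. The coefficients are smooth, as the algebra is the same at every point. So the $(j-1)$-jet of $a$ satisfies a linear ordinary differential equation along every curve. This gives the regularity statement and the case of an open subset. If $\cD a=0$ and $a$ vanishes on a hypersurface, which may be part of $\p M$, injectivity of the symbol at the conormal shows that its whole Taylor series vanishes there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Push the boundary slightly outwards over a small ball $\Gamma'\Subset\Gamma$, and extend the metric, the bundles and the $P_j$ smoothly. If the displacement is small, the Dirichlet problems on the larger manifold are still uniquely solvable. Let $X$ be its interior, $\Omega$ the added open cap and $G_j$ the Dirichlet Green operators. Extend $B$ by zero and put $H=G_2BG_1$.

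For $f$ and $f'$ compactly supported in $\Omega$, the restrictions of $G_1f$ and $G_2^tf'$ to $M$ belong to $\cS_\Gamma(P_1)$ and $\cS_\Gamma(P_2^t)$. So (\ref{eq:hyp}) says that $H$ vanishes on $\Omega\times\Omega$, and Proposition \ref{prop:global} applies. Replace $T$ by its reduced form, changing $T'$ accordingly.

On a relatively compact connected open set containing $\Omega_0$, let $a_L$ be the top coefficient of $T$. If $L\ge m$, then $\cD a_L=0$ by (\ref{eq:rec}), and so $a_L=0$ by Lemma \ref{lem:kill}. Hence $T$ has order at most $m-1$, and then so has $T'$. This proves (i). On $\Omega$, where $B=0$, the same argument gives $T=0$.

Now let $B$ be smooth on $M$. By (\ref{eq:rec}), Lemma \ref{lem:kill} and descending induction on $l$, each $a_l$ is smooth on $M$. Hence so is $T'$. As $a_l$ is in $H^2_\loc(X)$ and vanishes on $\Omega$, it vanishes on $\Gamma'$ together with its first derivatives. For $u\in\cS_\Gamma(P_1)$, let $w$ solve $P_2w=Bu$ with $w=0$ on $\p M$. By (\ref{eq:hyp}) and Green's formula, $\nabla_\nu w=0$ on $\Gamma$. So $w-Tu$ solves $P_2$ with zero Cauchy data on $\Gamma'$, and therefore $w=Tu$.

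A reduced operator which annihilates $\cS_\Gamma(P_1)$ is zero. For its composition with $G_1$ has kernel supported on the diagonal, as in the proof of Proposition \ref{prop:global}, so the operator has the form $SP_1$. Thus $T$ does not depend on the choice of $\Gamma'$, and its coefficients and their first derivatives vanish on all of $\Gamma$. The converse follows from Green's formula.
\end{proof}

To deduce the corollaries we allow non-zero Cauchy data.

\begin{lemma}\label{lem:data}
Let $P_1,P_2$ be as in Theorem \ref{thm:main}, and let $B$ and $T_0$ be smooth differential operators of orders $m$ and $l$. Suppose that for each $u\in\cS_\Gamma(P_1)$ there is a smooth $w$ such that $P_2w=Bu$, the support of $w|_{\p M}$ is contained in that of $u|_{\p M}$, and $w$ has the same Cauchy data on $\Gamma$ as $T_0u$. Then $w=Tu$ for a smooth reduced operator $T$ of order at most $\max(m-1,l)$, with $P_2T\equiv B$. The coefficients of $T$ and of the reduced form of $T_0$ agree on $\Gamma$, together with their first derivatives.
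\end{lemma}

\begin{proof}
We may assume that $T_0$ is reduced. Let $\Gamma_1\Subset\Gamma$, and let $\chi\in C^\infty(M)$ equal $1$ near $\Gamma_1$ and vanish near $\p M\setminus\Gamma$. For $u\in\cS_{\Gamma_1}(P_1)$, the section $w-\chi T_0u$ vanishes on $\p M$ and has zero normal derivative on $\Gamma_1$. So $B-P_2\chi T_0$ satisfies (\ref{eq:hyp}) for $\Gamma_1$. Let $T_1$ be the reduced operator given by Theorem \ref{thm:main}, and put $T=\chi T_0+T_1$.

For every $u\in\cS_\Gamma(P_1)$, the difference $w-Tu$ solves $P_2$ with zero Cauchy data on $\Gamma_1$. Hence $w=Tu$, and $T$ is independent of $\Gamma_1$. A top coefficient of order greater than $\max(m-1,l)$ would satisfy $\cD a=0$ and vanish on $\Gamma$, so it is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Extend $S$ to a collar by parallel transport along the normal geodesics, and cut it off, to obtain $T_0$. Apply Lemma \ref{lem:data} with $B=0$, taking for $w$ the solution with boundary value $S(u|_{\p M})$. By (\ref{eq:rec}), the coefficient $a_l$ of $T$ satisfies $\cD a_l=0$.
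\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
If $h=\mathcal L_Vg$ with $V$ as stated, the flow of $V$ shows that the derivative vanishes. For the other direction we may assume $k<n$, since the Hodge star exchanges $k=n$ and $k=0$.

Let $u_\epsilon$ be the harmonic form for $g_\epsilon$ with Dirichlet data $f$, let $u=u_0$, and let $w$ be the derivative in $\epsilon$. Then $\Delta w=-\dot\Delta u$. The derivatives of the four boundary quantities in $\Pi_g$ vanish on $\Gamma$. These four identities express $w|_\Gamma$ algebraically in $u$, and $\nabla_\nu w|_\Gamma$ as a first order operator applied to $u$. So there is a first order operator $T_0$, with first order coefficients vanishing on $\Gamma$, such that $T_0u$ satisfies the four identities in place of $w$ for every smooth form $u$. By Lemma \ref{lem:data}, $w=Tu$ with $T=a_1\cdot\nabla+a_0$. Moreover $\Delta T+\dot\Delta\equiv0$, $a_1=0$ on $\Gamma$, and $T$ also satisfies the four identities for every smooth $u$.

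The second order part of $\dot\Delta$ is $h^{ij}\nabla_i\nabla_j$. So (\ref{eq:rec}) gives $2\cD a_1=h^\circ\otimes I$, where $h^\circ$ is the trace-free part of $h$. By Lemma \ref{lem:kill}, the component of $a_1$ with values in trace-free endomorphisms is zero. Thus $a_1=V\otimes I$ for a vector field $V$ vanishing on $\Gamma$, and
\[h=\mathcal L_Vg+2\phi g\]
for some function $\phi$. By naturality, the pair $(\mathcal L_Vg,\mathcal L_V)$ satisfies the same equation and the same identities on $\Gamma$ as $(h,T)$. So does the difference $(2\phi g,a)$, where $a=T-\mathcal L_V$ has order zero. We show that $\phi=0$.

Put $c=n-2k$. Under the variation $2\phi g$ we have $\dot*=c\phi\,*$ and $\dot\delta=-2\phi\delta-c\,\iota_{\nabla\phi}$ on $k$-forms. In an orthonormal frame this gives
\[\dot\Delta=-2\phi\Delta+\sum_i\big(2S_i-(c-2)\phi_i\big)\nabla_i-c\mathcal H,\]
where $S_i=d\phi\wedge\iota_i-e^i\wedge\iota_{\nabla\phi}$ and $\mathcal H=\sum\phi_{ij}\,e^i\wedge\iota_j$. Write $\Delta=\nabla^*\nabla+\mathcal R$ and $\theta=\tr\Hess\phi$. Since $\sum\nabla_iS_i=0$, the terms of order one and zero in $\Delta a+\dot\Delta\equiv0$ are
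\begin{equation}\label{eq:conf}
\nabla_ia=S_i-\tfrac12(c-2)\phi_iI,\qquad\tfrac12(c-2)\theta I+[\mathcal R,a]=c\mathcal H.
\end{equation}

On $\Gamma$, the two Dirichlet identities say that $a=-c\phi\,\pi_{\mathrm n}$, where $\pi_{\mathrm n}$ is the projection on normal forms. The coefficients of $\nabla_\nu u$ in the two Neumann identities then give $(c-2)\phi=0$ and, if $k>0$, $(c+2)\phi=0$. Hence $\phi=0$ and $a=0$ on $\Gamma$. If $k>0$, the first equation in (\ref{eq:conf}) in tangential directions gives $\p_\nu\phi=0$. If $k=0$, the Neumann identity gives $\p_\nu a=0$, and again $\p_\nu\phi=0$.

The trace of the second equation in (\ref{eq:conf}) is a non-zero multiple of $(c^2-2n)\theta=0$. If $c^2\ne2n$, then $\phi$ is harmonic with zero Cauchy data on $\Gamma$, so $\phi=0$. If $c^2=2n$, then $c\ne0$ and $0<k<n$, and the same equation expresses the trace-free part of $\Hess\phi$ linearly in $a$. Taking its divergence expresses $d\theta$ linearly in $a$ and $d\phi$. Thus $(a,d\phi,\theta)$ satisfies a homogeneous linear ordinary differential equation along every curve. On $\Gamma$ we have $a=0$ and $d\phi=0$, so $\Hess\phi$ is a multiple of $g$ which vanishes in tangential directions, and $\theta=0$. Hence $\phi=0$ in this case too.

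It follows that $a=0$, $h=\mathcal L_Vg$ and $w=\mathcal L_Vu$. On $\p M\setminus\overline\Gamma$ both $u$ and $w$ vanish, so $g(V,\nu)\nabla_\nu u=0$ there. For $u\ne0$, the derivative $\nabla_\nu u$ cannot vanish on an open part of this set. Therefore $V$ is tangent to $\p M$.
\end{proof}

\end{document}
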